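\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\CC}{\mathbb C}\nc{\Z}{\mathbb Z}\nc{\fg}{\mathfrak g}\nc{\cO}{\mathcal O}
\nc{\la}{\lambda}\nc{\La}{\Lambda}\nc{\vp}{\varphi}\nc{\ep}{\epsilon}\nc{\om}{\omega}
\nc{\bi}{\mathbf i}\nc{\bj}{\mathbf j}\nc{\bs}{\mathbf s}\nc{\bx}{\mathbf x}
\nc{\sT}{\mathscr T}\nc{\sC}{\mathscr C}\nc{\oW}{\overline{\mathcal W}}
\nc{\Hom}{\operatorname{Hom}}\nc{\Ext}{\operatorname{Ext}}\nc{\Tor}{\operatorname{Tor}}
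\nc{\Spec}{\operatorname{Spec}}\nc{\gr}{\operatorname{gr}}
\nc{\HC}{\mathsf{HC}^{\mathrm{int}}}\nc{\Fun}{\mathsf{Fun}}\nc{\Fin}{\mathsf{Fin}}
\nc{\mmod}{\operatorname{-mod}}\nc{\Lo}{\otimes^{L}}

\title[Harish-Chandra bimodules for truncated shifted Yangians]
{Harish-Chandra bimodules for truncated shifted Yangians\\ and morphisms of 2-representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Category $\cO$ for the Coulomb branch algebras of a quiver is a 2-representation of the associated Kac-Moody algebra. This categorifies the objects of the geometric Satake correspondence. We categorify its morphisms. In every symmetric Kac-Moody type, and for every shift, we prove that integrable Harish-Chandra bimodules between Coulomb branch algebras with integral flavours are equivalent to morphisms between the corresponding 2-representations, truncated at the shift. Tensor product of bimodules corresponds to composition.

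It follows that the simple bimodules are indexed by pairs of finite-dimensional simple modules, and that their Grothendieck group is a space of intertwiners. For quantized affine Grassmannian slices of type ADE with dominant shift, we show that all simple Harish-Chandra bimodules are integrable, so the classification is complete.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Categorifying the geometric Satake correspondence}
Let $\fg$ be the symmetric Kac-Moody algebra of a quiver $\Gamma$. A dominant weight $\la$ and a weight $\mu\le\la$ determine a Coulomb branch $\oW^\la_\mu$ \cite{BFN}. Its quantizations $Y^\vp_\mu$ depend on a flavour $\vp$, which for us includes the choice of $\la$. In finite type, $\oW^\la_\mu$ is a generalized affine Grassmannian slice and $Y^\vp_\mu$ is a truncated shifted Yangian \cite{KWWY14,BFNslices,Wee}. The central quotients of $U(\mathfrak{gl}_n)$ and of its finite W-algebras are examples.

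Suppose that $\vp$ is integral (Section \ref{sec:data}), and let $\cO^\vp_\nu$ be the integral part of category $\cO$ for $Y^\vp_\nu$. Building on \cite{KTWWY}, Kamnitzer, Webster, Weekes and Yacobi \cite[Th.~1.3, 1.4]{KWWY} proved that parabolic restriction and induction make $\cO^\vp=\bigoplus_\nu\cO^\vp_\nu$ a 2-representation of $\fg$. Its complexified Grothendieck group $V^\vp$ is a quotient of a tensor product $V(\la_1)\otimes\cdots\otimes V(\la_m)$, and agrees with it in any given weight when the flavours are far apart.

This accounts for the objects in the geometric Satake correspondence. The correspondence also identifies morphisms: intertwiners between two tensor products form the top Borel-Moore homology of a fibre product of convolution varieties. Such fibre products are quantized by Harish-Chandra bimodules \cite{BPW}, while intertwiners are categorified by morphisms of 2-representations. A categorified Satake equivalence therefore has to answer the following question.

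\begin{Question}\label{qu}
Are Harish-Chandra bimodules over truncated shifted Yangians the same as morphisms between the 2-representations $\cO^\vp$?
\end{Question}

\subsection{The equivalence}
Let $\vp,\vp'$ be integral flavours, possibly for different weights $\la,\la'\ge\mu$. We write $\HC(Y^\vp_\mu,Y^{\vp'}_\mu)$ for the category of Harish-Chandra bimodules that are {\bf integrable} (Definition \ref{def:HC}). Integrability is the analogue, for the Gelfand-Tsetlin subalgebra, of asking that the adjoint action of a Cartan subalgebra integrate to the torus.

Let $\Fun_{\ge\mu}(\cO^{\vp'},\cO^\vp)$ be the category of families of right exact functors $\cO^{\vp'}_\nu\to\cO^\vp_\nu$, for $\nu\ge\mu$, which are strongly equivariant and linear over the natural central action of symmetric functions (Definition \ref{def:eq}). In finite type the restriction $\nu\ge\mu$ is vacuous for $\mu$ low enough. Our main result answers Question \ref{qu}.

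\begin{Theorem}[Theorem \ref{th:main}]\label{th:A}
There is an equivalence of abelian categories
\[\HC(Y^\vp_\mu,Y^{\vp'}_\mu)\cong\Fun_{\ge\mu}(\cO^{\vp'},\cO^\vp)\]
taking tensor product to composition. The weight $\mu$ component of the functor attached to $M$ is $M\otimes_{Y^{\vp'}_\mu}-$.
\end{Theorem}

The left side involves one weight $\mu$ and makes no reference to a categorical action. Thus a single bimodule determines its own parabolic restrictions, and every equivariant functor comes from a bimodule.

\subsection{Simple bimodules}
Let $\Fin^\vp_\nu$ be the set of finite-dimensional simple modules in $\cO^\vp_\nu$, and let $V[\nu]$ denote the isotypic component of highest weight $\nu$ in $V$.

\begin{Theorem}[Corollary \ref{co:simples}]\label{th:B}
The category $\HC(Y^\vp_\mu,Y^{\vp'}_\mu)$ has finite length, and its simple objects are in bijection with $\bigsqcup_{\nu\ge\mu}\Fin^\vp_\nu\times\Fin^{\vp'}_\nu$. Its complexified Grothendieck group is
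\[\bigoplus_{\nu\ge\mu}\Hom_\fg\big(V^{\vp'}[\nu],V^\vp[\nu]\big).\]
\end{Theorem}

For example, a regular integral central quotient of $U(\mathfrak{sl}_2)$ has two simple Harish-Chandra bimodules, matching the two summands of $\CC^2\otimes\CC^2$.

Integrability cannot be dropped in general: the algebra $D(\CC^\times)$ has a continuous family of simple Harish-Chandra bimodules. It can be dropped for the original slices of \cite{KWWY14}.

\begin{Theorem}[Theorem \ref{th:conical}]\label{th:C}
If $\Gamma$ is of type ADE and $\mu$ is dominant, then every simple Harish-Chandra $(Y^\vp_\mu,Y^{\vp'}_\mu)$-bimodule is integrable, and Theorem \ref{th:B} holds for the category of all Harish-Chandra bimodules.
\end{Theorem}

\subsection{Earlier work}
For enveloping algebras, Bernstein and Gelfand \cite{BG} described Harish-Chandra bimodules through their action on category $\cO$, and Theorem \ref{th:A} is an analogue of their result. Their proof uses the projective bimodules $V\otimes U(\mathfrak{gl}_n)$, for which no substitute was available here. For conical symplectic singularities, Losev \cite{Lo} classified the simple bimodules of full support over a single quantization, excluding slices of type $E_8$. We use his theorem in the proof of Theorem \ref{th:C}. In type A, Mackaay and Webster \cite{MW} categorified webs by bimodules over KLRW algebras and proposed doing the same in other types. The representations $V^\vp$ are studied in \cite{KTWWY,KLLPW}.

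We rely on Webster's description of Coulomb branch algebras by diagrams on a cylinder \cite{WebK,WebC}, and on his method of comparing Gelfand-Tsetlin weight spaces \cite{WebGT}. Our classification of simple equivariant functors is a version of Rouquier's isotypic filtration \cite{Rou}.

\subsection{Outline of the proof}
Three algebras appear: the planar KLRW algebra $A$, its finite-dimensional quotient $T$, which describes category $\cO$, and the cylindrical algebra $C\supset A$, which describes $Y^\vp_\mu$. In Sections \ref{sec:KLRW} and \ref{sec:eq} we use a tilting module to extend every equivariant $T$-bimodule to an $A$-bimodule that we call local. A local bimodule can be wrapped around the cylinder, and the result is Harish-Chandra.

The converse is proved in Section \ref{sec:equiv}. We show that an integrable bimodule is induced from the centralizer of the Gelfand-Tsetlin subalgebra. Conjugation by a monopole operator defines a difference equation on this centralizer, and the Harish-Chandra condition forces it to be trivial. Its solutions are the parabolic restriction of the bimodule.

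\section{KLRW algebras}\label{sec:KLRW}

\subsection{Quiver data}\label{sec:data}
We take $\Gamma$ without oriented cycles, which allows every symmetric generalized Cartan matrix. Let $I$ be its vertex set and $n_{ij}$ the number of arrows $j\to i$. Order $I$ so that $n_{ij}=0$ unless $i<j$. The simple roots are linearly independent, and we identify $k\in\Z^I$ with $\sum k_i\alpha_i$. For a weight $\nu$, put $\nu^i=\langle\alpha_i^\vee,\nu\rangle$.

An {\bf integral flavour} $\vp$ consists of dominant weights $\la_1,\dots,\la_m$ with sum $\la$ and integers $\vp_1<\dots<\vp_m$, where $m\geq 1$. In the language of \cite{KWWY}, the edges of $\Gamma$ have flavour $0$, and $\la_r^i$ of the framing edges at $i$ have flavour $\vp_r$. When $\Gamma$ is a tree, every integer-valued flavour has this form after adding a coboundary.

Let $\La$ be the ring of symmetric functions in one alphabet for each $i\in I$. Let $\La_u$ be its quotient in which only $u_i$ variables of the $i$th alphabet are kept.

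\subsection{Planar diagrams}
Let $u=\la-\nu$. A {\bf word} of weight $\nu$ contains the red letters $\la_1,\dots,\la_m$, in this order, and $u_i$ black letters $i$. The KLRW algebra $A_\nu$ \cite[Ch.~4]{Web} is spanned by dotted diagrams between words in which red strands do not cross. We use its faithful polynomial representation. Each black strand $a$ has a label $i_a$ and a variable $x_a$, and $x=0$ on red strands. Write $s$ for the bare transposition of two neighbouring strands.
\begin{itemize}
\item A dot multiplies by the variable of its strand.
\item A crossing of black strands with equal labels acts by $\psi=(x_a-x_{a+1})^{-1}(1-s)$.
\item Any other crossing, with $p$ moving right past $q$ as we read upward, acts by $s\,(x_p-x_q)^{n(p,q)}$. Here $n(i,j)=n_{ij}$, $n(\la_r,i)=\la_r^i$ and $n(i,\la_r)=0$.
\end{itemize}
We grade $A_\nu$ by polynomial degree. It is finite over the central subalgebra $\La_u$, and it is zero unless $u\ge0$. Reduced diagrams $\psi_w$ form a basis over the polynomials in the dots. Without red strands we get the KLR algebra $R_k$, with centre $\La_k$.

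Placing diagrams side by side gives two maps $R_k\otimes A_\nu\to A_{\nu-k}$, written $y|a$ and $a|y$. We call the strands of $y$ {\bf marked}. Let $e^l_k,e^r_k$ be the two images of $1$, and $E^l_k,E^r_k$ the restriction functors. Induction is written $U\circ X$ and $X\circ U$. For a sequence $\bi$ in $I$, we also write $\bi$ for the corresponding projective KLR module. We abbreviate the index $\alpha_i$ to $i$, write $x$ for the dot on a single marked strand, and put $e^r=\sum_ie^r_i$.

The basis theorem gives the following Mackey formulas, and their reflections in both axes. For KLR algebras see \cite[\S2.6]{KL} and \cite[Th.~2.2]{LV}. The proofs are unchanged, since red strands are never marked.
\begin{enumerate}[label=(M\arabic*)]
\item $Ae^l_k$ is a projective right $R_k\otimes A_\nu$-module, with one summand for each shuffle.
\item There is an isomorphism $j\circ E^l_iX\oplus\delta_{ij}X[x]\to E^l_i(j\circ X)$. On the first summand it crosses the two leftmost strands.
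\item The coefficient of the longest shuffle is a bimodule map $\ep\colon e^r_kAe^l_k\to R_k\otimes A_\nu$. The resulting pairing of $e^r_kA$ with $Ae^l_k$ is unitriangular on shuffles, hence perfect. So $E^r_k$ is left adjoint to induction on the left.
\item The same coefficient gives a natural surjection $\ep_{U,X}\colon E^r_i(U\circ X)\to(E^r_iU)\circ X$ with kernel $U\circ E^r_iX$. It is transitive: $\ep_{U,U'\circ X}=(\ep_{U,U'}\circ X)\,\ep_{U\circ U',X}$.
\end{enumerate}

We also need R-matrices, as in \cite{KKK}. Put $D_j(z)=\prod(z-x_b)$, the product over unmarked strands with label $j$. Let $\rho_k\in e^r_kAe^l_k$ be the longest shuffle, with each crossing of equal labels replaced by $s=1+(x_{a+1}-x_a)\psi$. Define $\bar\rho_k\in e^l_kAe^r_k$ likewise. Up to a sign that we absorb in $\bar\rho_k$, these are the bare permutations multiplied by
\begin{equation}\label{eq:rho}
\prod_{a}\prod_jD_j(x_a)^{n_{i_aj}}\qquad\text{and}\qquad\prod_ax_a^{\la^{i_a}}\prod_jD_j(x_a)^{n_{ji_a}},
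\end{equation}
where $a$ runs over marked strands. Both commute with $R_k\otimes A_\nu$, and $\ep(\rho_k)=D_k:=\prod_aD_{i_a}(x_a)$. We choose the sign of the mirror image $\bar\ep$ of $\ep$ so that $\bar\ep(\bar\rho_k)=D_k$.

\subsection{Steadied quotients}
Let $T_\nu=A_\nu/A_\nu e^rA_\nu$. By \cite[Ch.~4]{Web}, this algebra is finite-dimensional. The functors $E_i=E^l_i$ and $F_i=T\otimes_A(i\circ-)$ on its modules are exact, preserve projectives, and form a 2-representation categorifying $V(\la_1)\otimes\dots\otimes V(\la_m)$. For one red strand of weight $\eta$, we get the cyclotomic quotient $T^{(\eta)}$ of the KLR algebra.

Call a word {\bf admissible} if we can attach integers to its letters, with $\vp_r$ attached to $\la_r$, so that they weakly increase and letters with equal integers appear red first, then in the order of $I$. This property survives deleting a black letter or adding one at either end. If the gaps between the $\vp_r$ exceed the number of black letters, every word is admissible.

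Let $e$ be the sum of the admissible idempotents and $T^\vp=eTe$. By (M1), $e^l_iAe$ and $e^r_iAe$ are generated as left modules by diagrams with admissible top. Hence the summands of $Te$ are stable under $E_i$ and $F_i$, and the action descends to $T^\vp$-modules. This is the 2-representation of \cite[\S9]{KWWY}: we have $\cO^\vp_\nu\cong T^\vp_\nu\mmod$. We recall the equivalence in Section \ref{sec:Y}.

\subsection{A tilting module}
The next sequence is due to Kang and Kashiwara \cite{KK} for cyclotomic quotients.

\begin{Lemma}\label{le:KK}
For $X\in T\mmod$ there is an exact sequence $0\to X\circ i\to i\circ X\xrightarrow{q}F_iX\to0$.
\end{Lemma}
\begin{proof}
By (M2) and (M4), $E^r_j$ takes both $X\circ i$ and $i\circ X$ to $\delta_{ij}X[x]$. Adjunction gives a $\CC[x]$-linear map $X\circ i\to i\circ X$ that is bijective after applying $e^r$. Its cokernel is $T\otimes_A(i\circ X)$. Its kernel is a finitely generated $T$-module, so it is a finite-dimensional submodule of a free $\CC[x]$-module, and is zero.
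\end{proof}

\begin{Lemma}\label{le:full}
The $A$-module $T$ is perfect and $T\Lo_AT=T$. For every $T$-module $X$ we have $\Ext_A^{>0}(T,X)=0$ and $T\Lo_A(\bj\circ X)=F_\bj X$.
\end{Lemma}
\begin{proof}
We prove the first sentence for each summand $P=T1_\bs$, by induction on the length of the word $\bs$. If $\bs$ begins with $i$, then $P=F_iX$ with $X$ projective. Since $Te^r=0$, Lemma \ref{le:KK} shows that $P$ is perfect and that
\[T\Lo_AP=T\Lo_A(i\circ X)=F_i(T\Lo_AX)=P.\]
If $\bs$ begins with $\la_1$, let $A^-,T^-$ be the algebras without that strand. Induction $\la_1\circ-$ from $A^-$ is exact and commutes with $E^r_i$. So $P=\la_1\circ X$ for a projective $T^-$-module $X$, and $T\Lo_AP=\la_1\circ(T^-\Lo_{A^-}X)=P$. The second sentence follows from the first and the exactness of $F_i$.
\end{proof}

Let $\sT$ be the category of summands of finite sums of modules $\bj\circ P$, with $P\in T\mmod$ projective. Put $F_kP=T\otimes_A(R_k\circ P)$.

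\begin{Proposition}\label{pr:tilt}\hfill
\begin{enumerate}
\item For $P,X\in T\mmod$ with $P$ projective, $\Ext^{>0}_A(\bi\circ P,\bj\circ X)=0$, and
\[\Hom_R(\bi,\bj\circ R_k)\otimes_{R_k}\Hom_T(F_kP,X)\cong\Hom_A(\bi\circ P,\bj\circ X)\]
by $f\otimes g\mapsto(\bj\circ gq)(f\circ P)$. Here $k$ is the difference of the contents of $\bi$ and $\bj$.
\item The module $A_\nu$ has a finite coresolution by objects of $\sT$. Thus $K^b(\sT)$ is the category of perfect complexes.
\end{enumerate}
\end{Proposition}
\begin{proof}
By adjunction we must compute $\Ext(P,-)$ on the restriction of $\bj\circ X$ along $\bi$. By (M2), this restriction is the sum of $\Hom_R(\bi,\bj\circ R_k)\otimes_{R_k}E^l_kX$ and of modules of the form $j\circ X'$. The latter contribute nothing, by (M3) and $e^rP=0$. Lemma \ref{le:full} gives (1).

So $K^b(\sT)$ is a thick subcategory of the perfect complexes. By Lemma \ref{le:KK} it is stable under $-\circ i$, and by induction on the number of strands it contains $A_\nu e^r$. The ideal $J=Ae^rA$ is perfect and $T\Lo_AJ=0$. Hence the minimal graded projective resolution of $J$ is killed by $T\otimes_A-$, and involves only summands of $Ae^r$. So $J$, and with it $A_\nu$, lies in $K^b(\sT)$.

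Let $Z^\bullet$ represent $A_\nu$, with lowest term $Z^{-p}$. If $p>0$, the map $Z^\bullet\to Z^{-p}[p]$ is null-homotopic, so the first differential splits and $Z^{-p}$ can be removed.
\end{proof}

\section{Equivariant bimodules}\label{sec:eq}

From now on we fix two integral flavours, and use primes for everything attached to the second. We also fix $\mu\le\la,\la'$, and only consider weights $\nu\ge\mu$.

\subsection{Morphisms of 2-representations}
Let $(H,H')$ be $(A,A')$, $(T,T')$ or $(T^\vp,T^{\vp'})$.

\begin{Definition}\label{def:eq}
An {\bf equivariant bimodule} is a family of finitely generated $(H_\nu,H'_\nu)$-bimodules $B_\nu$, on which the two actions of $\La$ agree, with maps $B_\nu\to B_{\nu-\alpha_i}$, $b\mapsto i|b$. We require
\[i|(aba')=(i|a)(i|b)(i|a'),\qquad x\,(i|b)=(i|b)\,x,\qquad\psi\,(i|j|b)=(j|i|b)\,\psi,\]
where $x$ and $\psi$ act on the marked strands, and that the multiplication maps
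\begin{equation}\label{eq:mult}
He^l_i\otimes_{H_\nu}B_\nu\to B_{\nu-\alpha_i}e^l_i,\qquad B_\nu\otimes_{H'_\nu}e^l_iH'\to e^l_iB_{\nu-\alpha_i}
\end{equation}
be bijective. For $(T^\vp,T^{\vp'})$ we denote this category by $\Fun_{\ge\mu}(\cO^{\vp'},\cO^\vp)$.
\end{Definition}

The first map says that $B\otimes-$ commutes with $F_i$. The second is its mate, and says that $B\otimes-$ commutes with $E_i$. So these are the right exact, $\La$-linear morphisms of 2-representations in the sense of \cite{Rou}. They are closed under tensor product. Since $E_i$ and $F_i$ are exact, $\Fun_{\ge\mu}$ is abelian of finite length.

\subsection{Simple equivariant bimodules}
Let $\Fin^\vp_\nu$ be the set of simple $T^\vp_\nu$-modules killed by all $E_i$. Section \ref{sec:Y} shows that this agrees with the notation of the introduction. By \cite[Prop.~5.20]{CR}, their classes form a basis of the highest weight vectors of weight $\nu$ in $V^\vp$.

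\begin{Proposition}\label{pr:simples}
Every object of $\Fun_{\ge\mu}(\cO^{\vp'},\cO^\vp)$ has a finite filtration by quotients of graded objects $\Delta(L,L')$, where $(L,L')\in\bigsqcup_{\nu\ge\mu}\Fin^\vp_\nu\times\Fin^{\vp'}_\nu$. Each $\Delta(L,L')$ has a unique simple quotient, and these are the simple objects, without repetition. The complexified Grothendieck group is $\bigoplus_{\nu\ge\mu}\Hom_\fg(V^{\vp'}[\nu],V^\vp[\nu])$.
\end{Proposition}
\begin{proof}
Let $L\in\Fin^\vp_\nu$. The module $E_iF_iL$ has length $\nu^i$, so the nilpotent operator $x$ satisfies $x^{\nu^i}=0$ on it, and hence on $F_iL$. Thus $\mathbf FL=\bigoplus_kF_kL$ is a $(T^\vp,T^{(\nu)})$-bimodule.

We claim that it is equivariant. It is $\La$-central because $L$ is killed by symmetric functions of positive degree. The first map in \eqref{eq:mult} is bijective by construction, and the second is surjective by (M2). The map $[P]\mapsto[\mathbf FL\otimes P]$ from $V(\nu)$ to $V^\vp$ commutes with the lowering operators and preserves highest weight vectors, so it is a map of $\fg$-modules. The two sides of the second map therefore have the same dimension.

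The same construction applies to the right module $L'^*$. Put $\Delta(L,L')=\mathbf FL\otimes_{T^{(\nu)}}\mathbf FL'^*$. It is graded, since simple modules over a finite-dimensional graded algebra are gradable. It lives in weights $\le\nu$ and is generated by its simple component $L\otimes L'^*$ of weight $\nu$. So it has a unique simple quotient, and that quotient determines $L$ and $L'$.

If $B\neq0$, choose $\nu$ maximal with $B_\nu\ne0$. By \eqref{eq:mult}, $e^l_iB_\nu=B_\nu e^l_i=0$ for all $i$. So $B_\nu$ contains some $L\otimes L'^*$ as above, and the maps $b\mapsto\bi|b$ extend this inclusion to a nonzero morphism $\Delta(L,L')\to B$. This proves the first two statements, and shows that the $[\Delta(L,L')]$ are a basis of the Grothendieck group.

The Grothendieck group of projective $T^{\vp'}$-modules is the restricted dual of the semisimple module $V^{\vp'}$, and we identify the two. The map $[P]\mapsto[B\otimes P]$ commutes with the Chevalley generators in weights $\ge\mu$, so it defines an element of the stated direct sum. For $B=\Delta(L,L')$ it is the composite $V^{\vp'}\to V(\nu)\to V^\vp$ given by the functional $\dim\Hom(-,L')$ and the vector $[L]$. These composites form a basis.
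\end{proof}

\subsection{Local bimodules}
Given marked strands of content $k$, put $\bx^u=\prod_ax_a^{u_{i_a}}$. Since $z^{-u_j}D_j(z)$ is the image of a series in $\La[[z^{-1}]]$ that does not depend on $u$, the elements $\bx^{u'}D_k$ and $\bx^uD'_k$ are images of a single element $D\in\La_k\otimes\La$.

\begin{Lemma}\label{le:kappa}
Let $N$ be a $\La$-central $(A_{\nu-k},A'_{\nu-k})$-bimodule. Let $N^l\subset e^l_kNe^l_k$ and $N^r\subset e^r_kNe^r_k$ be $\La_k$-central subbimodules over $(R_k\otimes A_\nu,R_k\otimes A'_\nu)$ on which $D$ is injective. Suppose that $Ne^l_k=Ae^l_k\otimes N^l$ and $e^r_kN=N^r\otimes e^r_kA'$, and let $\ep,\ep'$ be the resulting surjections from $e^r_kNe^l_k$ to $N^l,N^r$. Then $\ep'=\kappa\ep$ for a bijection $\kappa\colon N^l\to N^r$, and $\kappa(n)$ is the unique element of $N^r$ with
\[\bx^{u'}\rho_k\,n=\kappa(n)\,\rho'_k\,\bx^u.\]
\end{Lemma}
\begin{proof}
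Let $D$ act on $e^r_kNe^l_k$, using the marked strands at the top for $\La_k$ and the unmarked strands at the bottom for $\La$. In any shuffle but the longest, some strand is marked at the top and unmarked at the bottom. So $D$ carries it to a combination of shorter shuffles, and is nilpotent on $\ker\ep$. Since $\ep'$ intertwines it with an injective operator, $\ker\ep\subset\ker\ep'$. By symmetry the kernels are equal, which defines $\kappa$.

The two sides of the displayed equation have images $\kappa(Dn)$ and $D\kappa(n)$ under $\ep'$. This gives uniqueness, and shows that their difference $c$ lies in $\ker\ep$. As $c$ commutes with $\La_k$, it is killed by a power of $D$ acting entirely at the bottom. That operator is injective on $Ne^l_k$ by (M1), so $c=0$.
\end{proof}

\begin{Definition}\label{def:local}
An equivariant $(A,A')$-bimodule $N$ is {\bf local} if there are maps $b\mapsto b|i$, compatible with the bimodule structures and commuting with the marked dot, such that
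\begin{equation}\label{eq:right}
Ae^r_i\otimes_{A_\nu}N_\nu\to N_{\nu-\alpha_i}e^r_i,\qquad N_\nu\otimes_{A'_\nu}e^r_iA'\to e^r_iN_{\nu-\alpha_i}
\end{equation}
are bijective and $x^{u'_i}\rho_i\,(i|b)=(b|i)\,\rho'_i\,x^{u_i}$.
\end{Definition}

By Lemma \ref{le:kappa}, the element $b|i$ is determined by $i|b$. In particular morphisms preserve it.

\begin{Lemma}\label{le:local}
In a local bimodule $(j|b)|i=j|(b|i)$, the elements $b|\bi$ commute with $R_k$, and
\[\bx^{u'}\rho_k(\bi|b)=(b|\bi)\rho'_k\bx^u,\qquad\bx^{u'}\bar\rho_k(b|\bi)=(\bi|b)\bar\rho'_k\bx^u.\]
This does not use the first map in \eqref{eq:right}.
\end{Lemma}
\begin{proof}
By (M1), $e^l_kN$ and $e^r_kN$ are summands of sums of copies of $N_\nu[\bx]$. So polynomials that are monic in one marked variable act injectively on them from the left. In particular, if $c\in e^r_kNe^r_k$ commutes with $\La_k$ and $c\rho'_k\bx^u=0$, then $c=0$, as we see by multiplying by $\bar\rho'_k$.

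On a word beginning with $ij$, the element $\rho_i$ factors as $(j|\rho_i)\phi$ with $\phi$ in the KLR algebra. So $j|(b|i)$ satisfies the equation that defines $(j|b)|i$, and the two are equal. Moving the marked strands one at a time now gives the first displayed equation. Since $\rho_k$ and the $\bi|b$ commute with $R_k$, so do the $b|\bi$.

By \eqref{eq:rho}, $\bx^{-2u}\bar\rho_k\rho_k$ is $\prod_ax_a^{\nu^{i_a}}$ times a series over $\La$ that is independent of $u$. Multiply the first equation by $\bar\rho_k$ on the left and $\bar\rho'_k$ on the right, and cancel this common factor. This gives the second.
\end{proof}

The same cancellation shows that tensor products of local bimodules are local.

\subsection{Extension to the KLRW algebra}

\begin{Theorem}\label{th:ext}
The functor $N\mapsto T\otimes_AN$ is an equivalence from local bimodules to equivariant $(T,T')$-bimodules, compatible with tensor products. Its inverse is exact on underlying bimodules and takes graded objects to graded objects.
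\end{Theorem}
\begin{proof}
If $N$ is local then $Ae^rN=Ne^rA'$ by \eqref{eq:right}, so $T\otimes_AN=N\otimes_{A'}T'$. Apply $T\otimes_A-$ to the first map in \eqref{eq:mult} and $-\otimes_{A'}T'$ to the second. We find that this bimodule is equivariant. Compatibility with tensor products also follows. We now start from an equivariant $(T,T')$-bimodule $B$, and write $BP$ for $B\otimes_{T'}P$.

\emph{Step 1: a functor on $\sT'$.} In Proposition \ref{pr:tilt}(1), the composite of $f\otimes g$ and $f'\otimes g'$ is $(f'\circ R_k)f\otimes g'F_{k'}(g)$. This formula uses only the action of the KLR algebras on the functors $F_i$. So $\hat B(\bj\circ P)=\bj\circ BP$ and $\hat B(f\otimes g)=f\otimes B(g)$ define a $\La$-linear functor from $\sT'$ to $A$-modules. We extend it to direct sums and to $K^b(\sT')$. It commutes with $i\circ-$.

For a module $X$ over $T$ or $T'$, (M4) gives $E^r_i(\bj\circ X)\cong(E^r_i\bj)\circ X$. Hence there is an $x$-linear isomorphism $\zeta\colon E^r_i\hat B\cong\hat BE^r_i$ on objects. It is natural for maps of $\bj$ and of $P$ because $\ep$ is natural. By transitivity of $\ep$, it is also natural for the maps $\bj\circ q$, and it intertwines the projections $\ep_{i,Z}$ and $\ep_{i,\hat BZ}$.

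\emph{Step 2: the bimodule.} Let $Z^\bullet$ be a coresolution of $A'_\nu$ in $\sT'$. We claim that $\hat BZ^\bullet$ has cohomology only in degree $0$, and we call this cohomology $N_\nu$. It is a finitely generated $\La$-central bimodule. Once the claim is known in weight $\nu$, applying $\hat B$ to finite projective resolutions gives
\begin{equation}\label{eq:hat}
\hat BZ=N_\nu\Lo_{A'}Z\qquad\text{for }Z\in\sT'.
\end{equation}

We use descending induction on $\nu$. By $\zeta$ and \eqref{eq:hat}, the complex $E^r_i\hat BZ^\bullet$ computes $N_{\nu+\alpha_i}\Lo e^r_iA'$, which lies in degree $0$ by (M1). So the higher cohomology of $\hat BZ^\bullet$ consists of $T$-modules. On the other hand $T'\otimes Z^\bullet$ is a complex of projectives representing $T'$, so Lemma \ref{le:full} gives
\begin{equation}\label{eq:TN}
T\Lo_A\hat BZ^\bullet=B\otimes_{T'}(T'\otimes_{A'}Z^\bullet)=B_\nu.
\end{equation}
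A nonzero $T$-module in the top degree would survive $T\Lo_A-$. This proves the claim.

\emph{Step 3: $N$ is local.} The functors $i\circ-$, $E^l_i$ and $E^r_i$ are exact and take $\sT'$ to sums of objects of $\sT'$. By \eqref{eq:hat}, an isomorphism commuting one of them with $\hat B$ gives one for $N\otimes-$, by taking $H^0$ on $Z^\bullet$.

For $i\circ-$ this defines $i|b$ and shows that the first map in \eqref{eq:mult} is bijective. Its mate $N\otimes E^l_iZ\to E^l_i(N\otimes Z)$ is bijective for $Z=P$, because $B$ is equivariant. It respects the decomposition (M2), so it is bijective for $Z=\bj\circ P$ by induction on $\bj$. It is therefore bijective for $Z=A'$, and $N$ is equivariant.

In the same way $\zeta$ defines $b|i$ and makes the second map in \eqref{eq:right} bijective. Its compatibility with $\ep_{i,A'}$ says that $\kappa(i|b)=b|i$ in Lemma \ref{le:kappa}. This is the equation in Definition \ref{def:local}, so Lemma \ref{le:local} applies.

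It remains to treat the first map in \eqref{eq:right}. Apply $E^r_j$ and decompose both sides by the mirror image of (M2). We get the sum of an identity map and of the same map in a higher weight, evaluated on $E^r_jA'$. By induction, the cohomology of the cone is killed by $e^r$. Both sides are killed by $T\Lo_A-$, by $Te^r=0$ and \eqref{eq:TN}. So the cone is zero.

\emph{Step 4: the constructions are inverse.} By \eqref{eq:TN}, $T\otimes_AN=B$. Conversely, let $N_0$ be local and $B=T\otimes_AN_0$. On $\sT'$ we have $N_0\otimes-=\hat B$, so $A'\to Z^0$ induces a morphism $N_0\to N$. It is the identity after $T\otimes_A-$, and by induction and \eqref{eq:right} it is bijective after applying $e^r$. So it is surjective, and its kernel is a quotient of $\Tor^A_1(T,N)=0$.

Finally, $B\mapsto\hat BZ^\bullet$ is exact, and respects gradings if we choose $Z^\bullet$ graded.
\end{proof}

\section{Harish-Chandra bimodules}

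\subsection{Cylindrical diagrams}
Put $v=\la-\mu$. An {\bf arrangement} is a word of weight $\mu$ whose red letters may come in any order and carry integers $c_r$. We extend the polynomial representation by putting $x=c_r\hbar$ on red strands, and letting red strands cross one another by bare transpositions. We add an operator $\om$ and its inverse. It moves the last letter to the front, across the seam of a cylinder, and satisfies $x\om=\om(x+\hbar)$ on that strand. For a red strand this raises $c_r$ by one.

Let $\sC_\hbar$ be the algebra generated by these operators. Let $C_\hbar=1_C\sC_\hbar1_C$, where $1_C$ is the sum of the words with all $c_r=0$. We write $t_a$ for the bare translation that winds the strand $a$ once to the right. Dropping the subscript $\hbar$ means setting $\hbar=1$.

We recall the basic properties of these algebras from \cite[\S3]{WebK}, \cite[\S6]{WebC} and \cite{Wee}. For each homotopy class $w$ of diagrams on the cylinder, choose a diagram $\psi_w$ with the least number $\ell(w)$ of crossings. Modulo diagrams with fewer crossings, dots slide and braid moves hold, and diagrams with a bigon vanish. So the $\psi_w$ span over the polynomials. They are triangular with respect to the bare permutations, so they are a basis, for every value of $\hbar$. We will use the following facts.
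\begin{enumerate}[label=(C\arabic*)]
\item A $C_\hbar$-module is an $A_\mu[\hbar]$-module $X$ with bijections $\om\colon e^r_iX\to e^l_iX$ such that $\om(a|i)=(i|a)\om$, $x\om=\om(x+\hbar)$, and $\om^2$ carries the crossing of the last two strands to that of the first two. These relations describe isotopy across the seam.
\item $C_\hbar$ is a projective right $A_\mu[\hbar]$-module. It has one summand for each $\psi_w$ that is shortest in its coset, and $A_\mu[\hbar]$ is the sum of those with $\ell(w)=0$. In such a $\psi_w$, the bottom word arises from the top word by moving the winding strands to the ends. The same holds on the left.
\item Let $\bs_\vp$ consist of the red letters with $c_r=\vp_r$, followed by the black letters in increasing order. Its endomorphism algebra is the Iwahori Coulomb branch algebra. This is a matrix algebra over the Coulomb branch algebra $Y_\hbar=e_0\sC_\hbar e_0$, where $e_0$ is the symmetrizing idempotent.
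\end{enumerate}
Thus $Y=Y^\vp_\mu$. We give $\hbar$ degree $1$. We give $\om$ degree $v_i-\sum_jn_{ij}v_j$ on a black strand with label $i$, and degree $0$ on a red strand.

\begin{Lemma}\label{le:noeth}
For arrangements $\bs,\bs'$, the space $1_\bs\sC_\hbar1_{\bs'}$ is a Noetherian module over the endomorphism algebra of either one.
\end{Lemma}
\begin{proof}
We treat the left action. Well-order the $w$ by length, and break ties by an order invariant under translations. For a submodule $U$, let $J_w(U)$ be the ideal of coefficients $f$ of leading terms $\psi_wf$ of its elements. If $t$ is a translation with $\ell(tw)=\ell(t)+\ell(w)$, then $J_w(U)\subset J_{tw}(U)$.

Suppose that $U_1\subsetneq U_2\subsetneq\cdots$, and choose $w_n$ with $J_{w_n}(U_n)\ne J_{w_n}(U_{n+1})$. Apply Dickson's lemma to the signed crossing numbers of pairs of strands. It gives a subsequence in which each $w_n$ is a translate of its predecessor, with lengths adding. The ideals $J_{w_n}(U_n)$ then increase strictly, which is impossible.
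\end{proof}

Set $\hbar=1$. A {\bf weight} $(\bs,\gamma)$ is an arrangement with a number $\gamma_a\in\CC$ on each black letter. Put $\gamma=c_r$ on red letters, and place the letters in order in the interval $(0,1)$. The {\bf longitude} of a letter is its number plus its position. Two weights are {\bf equivalent} if some bare affine permutation $w$ carries one to the other and preserves the order of longitudes among letters whose numbers are congruent modulo $\Z$.

\begin{Lemma}\label{le:equiv}
In this situation there are polynomials $g,\bar g$, nonzero at $\gamma$, such that $wg$ and $\bar gw^{-1}$ lie in $\sC$.
\end{Lemma}
\begin{proof}
In $\psi_w$ and $\psi_{w^{-1}}$, replace each crossing of equal labels by $s$. The other crossings contribute linear factors. One of them vanishes at $\gamma$ only if its two strands have congruent numbers and $w$ reverses their longitudes.
\end{proof}

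\subsection{Monopole operators}
Set $\hbar=0$. For $g\in\La_k$, define
\begin{align*}
z^+_k(g)&=\sum_Sg(x_S)\prod_{a\in S,\,b\notin S}(x_a-x_b)^{n_{i_ai_b}-\delta_{i_ai_b}}\prod_{a\in S}t_a,\\
z^-_k(g)&=\sum_Sg(x_S)\prod_{a\in S,\,b\notin S}(x_a-x_b)^{n_{i_bi_a}-\delta_{i_ai_b}}\prod_{a\in S}x_a^{\la^{i_a}}t_a^{-1},
\end{align*}
where $S$ runs over sets of black strands of content $k$. Up to sign these are the dressed minuscule monopole operators. Together with $\La$ they generate $Y_0=\CC[\oW^\la_\mu]$ \cite{Wee,MuW}. They commute with all of $\sC_0$. Their degrees depend on $k$, $g$ and $\mu$, but not on $\la$.

Let $a_s\in Ae^l_k$ and $a^s\in e^r_kA$ be dual bases for (M3). Then, in $C_0$,
\begin{equation}\label{eq:trace}
z^+_k(g)=\sum_sa_s\,g\,\om^{|k|}a^s,
\end{equation}
and likewise for $z^-_k(g)$, using $\bar\ep$ and $\om^{-1}$. Indeed the sum does not depend on the dual bases. After inverting the nonzero elements of $\La_v$, we may use the bare shuffles $w_S$ and the elements $\rho_kD_k^{-1}w_S^{-1}$, and then \eqref{eq:rho} gives the result.

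\subsection{The definition}
The next definition applies to bimodules over any pair of the algebras $Y,C,Y',C'$.

\begin{Definition}\label{def:HC}
A bimodule $M$ is {\bf Harish-Chandra} if $M=M_\hbar/(\hbar-1)$ for a graded $\CC[\hbar]$-linear bimodule $M_\hbar$, finitely generated on each side, such that the left and right actions of $\La$ and of all $z^\pm_k(g)$ agree on $M_\hbar/\hbar$.

A bimodule is {\bf integrable} if, for each $m\in M$, the bimodule $\La m\La$ is finitely generated on each side, and the left and right actions of the functions
\begin{equation}\label{eq:trig}
\sum_{i_a=i}\big(\exp(2\pi\sqrt{-1}\,d\,x_a)-1\big)\qquad(i\in I,\ d\ge1)
\end{equation}
agree on its completion at every maximal ideal of $\La_v\otimes\La_{v'}$.
\end{Definition}

We may take $M_\hbar$ torsion-free, so that it is the Rees module of a filtration $F$ on $M$. For $\la=\la'$ this is the usual notion of Harish-Chandra bimodule \cite{BPW,Lo}. For $\la\neq\la'$ it is the natural extension, since embeddings of slices match monopole operators \cite{MuW}. Integrability says that $M$ shifts Gelfand-Tsetlin weights by integers. For $U(\mathfrak{gl}_n)$, it follows from integrability of the adjoint action by Kostant's theorem \cite{Ko}.

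\begin{Lemma}\label{le:closed}
The bimodules $1_C\sC e_0$, $e_0\sC1_C$, $C$ and $Y$ have both properties. Each property is preserved by subquotients and tensor products. An extension of Harish-Chandra bimodules is Harish-Chandra.
\end{Lemma}
\begin{proof}
The four bimodules are Harish-Chandra by Lemma \ref{le:noeth}, which also handles subquotients. They are integrable because bare affine permutations commute with \eqref{eq:trig}. Completion is exact, and $\La(m\otimes n)\La$ is a subquotient of $\La m\La\otimes_\La\La n\La$, so integrability is preserved. For tensor products of Harish-Chandra bimodules, use the tensor product of the Rees modules.

Consider $0\to M^1\to M\to M^2\to0$. Lift generators of $M^2_\hbar$ to $M[\hbar^{\pm1}]$, and let $U$ be the bimodule they generate. Since $M^2_\hbar$ is finitely presented, $U\cap M^1[\hbar^{\pm1}]\subset\hbar^{-c}M^1_\hbar$ for some $c$. Then $M_\hbar=U+\hbar^{-c-1}M^1_\hbar$ reduces modulo $\hbar$ to the direct sum of the two reductions.
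\end{proof}

\section{Local bimodules and Harish-Chandra bimodules}\label{sec:equiv}

\subsection{Wrapping around the cylinder}
Let $N$ be local and let $X$ be a $C'_\hbar$-module. By \eqref{eq:mult} and \eqref{eq:right}, the formula
\[\om\big((b|i)\otimes\xi\big)=(i|b)\otimes\om\xi\]
defines bijections from $e^r_i(N_\mu\otimes_{A'}X)$ to $e^l_i(N_\mu\otimes_{A'}X)$. By Lemma \ref{le:local} they satisfy (C1). In particular $\Psi(N)=N_\mu\otimes_{A'}C'$ is a $(C,C')$-bimodule. The functor $\Psi$ is exact by (C2), and respects tensor products.

\begin{Proposition}\label{pr:Psi}
The bimodule $\Psi(N)$ is integrable and Harish-Chandra.
\end{Proposition}
\begin{proof}
As a $\La$-bimodule it is a quotient of a sum of copies of $C'$, so it is integrable. By Proposition \ref{pr:simples} (for widely spaced flavours), Theorem \ref{th:ext} and Lemma \ref{le:closed}, we may assume that $N$ is graded, with $b\mapsto i|b$ of degree $0$. Definition \ref{def:local} shows that $b\mapsto b|i$ has degree $\deg\om'-\deg\om$. So $M_\hbar=N_\mu\otimes_{A'}C'_\hbar$ is a graded bimodule.

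It is finitely generated on the right. The first maps in \eqref{eq:mult} and \eqref{eq:right} give $N_\mu\om^{\pm1}\subset C_\hbar N_\mu$, so it is finitely generated on the left.

Now set $\hbar=0$. Since $\La$ and the monopole operators are central, it suffices to show that they commute with each $b\in N_\mu$. For $\La$ this holds by definition. Apply Lemma \ref{le:kappa} to the two copies of $R_k\otimes N_{\mu+k}$ in $N_\mu$. By Lemma \ref{le:local} we have $\kappa(\bi|c)=c|\bi$, so $\om^{|k|}\kappa(n)=n\,\om^{|k|}$. By \eqref{eq:trace},
\[z^+_k(g)\,b=\sum_{s,t}a_s\,g\,\om^{|k|}\,\ep'(a^sba'_t)\,a'^t=\sum_{s,t}a_s\,\ep(a^sba'_t)\,g\,\om^{|k|}a'^t=b\,z^+_k(g).\]
The mirror argument, with $\bar\rho_k$ and $\bar\ep$, applies to $z^-_k(g)$.
\end{proof}

\subsection{Centralizers}
Until the end of this section, $M$ is an integrable Harish-Chandra $(C,C')$-bimodule.

A {\bf marking} $\sigma=(\bi,\bj)$ is a pair of sequences in $I$. Let $e_\sigma$ be the sum of the words that begin with $\bi$ and end with $\bj$, and mark those strands. Diagrams in which the marked strands are vertical span a subalgebra $A^\sigma=A_\nu[\bx]$. By (M1) and (C2), $Ce_\sigma$ is a projective right $A^\sigma$-module with $A^\sigma$ as a summand. In particular it is faithfully flat.

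Choose $u''\ge u,u',0$, and let $Z=\La_{u''}[\bx]$. It maps to the centres of $A^\sigma$ and $A'^\sigma$. Let $\Sigma\subset Z$ be the multiplicative set generated by $x_a+d$, $x_a-x_b+d$ and $D_j(x_a+d)$, for marked $a\ne b$ and $d\in\Z$, where $D_j$ is formed in $\La_{u''}$. We define $M^\sigma$ to be the centralizer of $Z$ in $e_\sigma Me_\sigma$.

\begin{Proposition}\label{pr:induced}
The multiplication maps
\[Ce_\sigma\otimes_{A^\sigma}M^\sigma\to Me_\sigma,\qquad M^\sigma\otimes_{A'^\sigma}e_\sigma C'\to e_\sigma M\]
are bijective. The $Z$-module $M^\sigma$ is finitely generated and has no $\Sigma$-torsion.
\end{Proposition}
\begin{proof}
By symmetry we treat the first map. Finite generation then follows from faithful flatness. For a closed point $p\in\Spec Z$, let a subscript $p$ denote tensor product on the right with the completed local ring $Z_p$. Call $p$ \emph{good} if the map is bijective at $p$ and $M^\sigma_p$ has no $\Sigma$-torsion. We must show that all points are good.

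Let $o$ be a point where the unmarked variables vanish, and the marked variables are non-integral and pairwise incongruent modulo $\Z$.

\emph{Step 1: the map is bijective at $o$.} Both sides are unions of finitely generated $Z_o$-modules that are stable under the dots. So they are direct sums of completed weight spaces. By integrability, the weights that occur are congruent to $o$ modulo $\Z$. Such a weight is equivalent to one lying over $o$: order its integral letters by longitude to get the unmarked word. By Lemma \ref{le:equiv}, it suffices to compare the weight spaces over $o$.

On the left, filter by the length of coset representatives $\psi_w$. Only the trivial coset takes weights over $o$ to weights over $o$, so we get $M^\sigma_o$. On the right, the functions \eqref{eq:trig} generate $Z_o$ topologically, because $\exp$ is a local isomorphism that separates the distinct coordinates of $o$. So the two actions of $Z$ agree on these weight spaces. Centralizers commute with flat base change, so we get $M^\sigma_o$ again.

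\emph{Step 2: a Zariski neighbourhood of $o$ is good.} Since $Me_\sigma$ is finitely generated over $C$, Step 1 gives a finitely generated subbimodule $N\subset M^\sigma$ with $N_o=M^\sigma_o$. The kernel and cokernel of $Ce_\sigma\otimes N\to Me_\sigma$ are finitely generated left $C$-modules that vanish at $o$. So they are killed on the right by some $f\in Z$ with $f(o)\ne0$. We may assume that $f$ also kills the kernel of $N\to N_o$.

Invert $f$. Then $Me_\sigma/N$ is a summand of a sum of copies of $N$, so it embeds in its completion at $o$. As $M^\sigma/N$ vanishes there, $M^\sigma=N$. This module embeds in $N_o$, on which $\Sigma$ acts invertibly. So every $p$ with $f(p)\neq0$ is good.

\emph{Step 3: spreading out.} Given $p$, divide the strands into blocks. Each marked strand is a block. The unmarked strands with a given coordinate form a block, and the red strands join the block with coordinate $0$. Congruent blocks are ordered by longitude, in the same way for all weights over $p$.

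Translate the blocks by integers that weakly increase in these orders, keeping the red block fixed. Call the translation $t$ and the new point $p'$. Each weight over $p$ is equivalent to its translate. So by Lemma \ref{le:equiv}, $t$ is an invertible element of the completions of $C$ and of $C'$.

The completion of $A^\sigma$ at $p$ is generated by weight idempotents, power series, bare transpositions between different blocks, and crossings within one block. The last involve only differences of variables in that block. So conjugation by $t$ identifies this completion with the one at $p'$, and likewise for $A'^\sigma$. It identifies $Z_p$ with $Z_{p'}$, and hence $M^\sigma_p$ with $M^\sigma_{p'}$. It takes elements of $\Sigma$ to divisors of elements of $\Sigma$. Right multiplication by $t^{-1}$ therefore identifies our maps at $p$ and at $p'$, and $p$ is good if and only if $p'$ is.

The points $p'$ are Zariski dense in the set of all complex translates of the non-red blocks. That set contains $o$. By Step 2, some $p'$ is good.
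\end{proof}

Write $M^\bi$ for $M^{(\bi,\varnothing)}$. By faithful flatness, Proposition \ref{pr:induced} gives
\begin{equation}\label{eq:steps}
M^\bi e^l_i=A_\nu e^l_i\otimes_{A_{\nu+\alpha_i}[x]}M^{\bi i},\qquad
e^l_iM^\bi=M^{\bi i}\otimes_{A'_{\nu+\alpha_i}[x]}e^l_iA'_\nu,
\end{equation}
and the same with $e^r_i$ and $M^{(\bi,i)}$. So Lemma \ref{le:kappa} gives a bijection $\kappa\colon M^{\bi i}\to M^{(\bi,i)}$. Conjugating by $\om$, we get a bijection
\begin{equation}\label{eq:rot}
M^{\bi i}\to M^{i\bi},\qquad m\mapsto\om\kappa(m)\om^{-1}.
\end{equation}

\subsection{The difference equation}
For one marked strand, \eqref{eq:rot} is an automorphism $\tau$ of $M^i$. It commutes with $A_\nu$ and $A'_\nu$, and $\tau x=(x-1)\tau$. The next lemma is the only place where we use the commutation of $M$ with monopole operators.

\begin{Lemma}\label{le:unip}
The operator $\tau$ is locally unipotent.
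\end{Lemma}
\begin{proof}
Put $r=\om\rho_ix^{u'_i}\in C$ and $r'=\om\rho'_ix^{u_i}\in C'$. Then $rm=\tau(m)r'$ for $m\in M^i$. Write $z^{u'_i}D_i(z)=z^{u_i}D'_i(z)=\sum_jc_jz^j$. At $\hbar=0$, both $r$ and $r'$ equal $\sum_jc_j\,z^+_i(x^j)\,e^l_i$, because this polynomial kills every term in which an unmarked strand winds. The $c_j$ are polynomials in $x$ and symmetric functions of all the dots. So if $m'\in e^l_iF_dMe^l_i$ is an eigenvector of $\operatorname{ad}x$, then $rm'-m'r'\in F_{d+\deg r-1}M$.

Let $m\in M^i\cap F_d$ and put $m_n=(1-\tau^{-1})^nm$. Applying the previous sentence $n$ times gives $r^nm_n\in F_{d+n\deg r-n}$. Multiplying by $(\bar\rho_i\om^{-1})^n$, we obtain
\begin{equation}\label{eq:drop}
f_nm_n\in F_{d+\deg f_n-n},
\end{equation}
where by \eqref{eq:rho} the element $f_n\in Z$ is monic in $x$ of degree $\deg f_n$.

Let $b_j$ generate $M^i$. Since $M_\hbar$ is finitely generated, $F_dMe^l_i\subset\sum_j(F_{d+c}C)b_j$ for a constant $c$ and all $d$. Apply the filtered projection $Ce^l_i\to A^\sigma$ to the first isomorphism of Proposition \ref{pr:induced}. This gives $M^i\cap F_d\subset\sum_j(F_{d+c}A^\sigma)b_j$, and the right side is a good filtration of the $Z$-module $M^i$.

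The finitely many associated primes of $M^i$ are permuted by $x\mapsto x-1$, so each has the form $\mathfrak p[x]$. Take the submodule killed by a maximal one, and repeat with the quotient. This gives a finite $\tau$-stable filtration whose subquotients are torsion-free over rings $(\La_{u''}/\mathfrak p)[x]$.

Suppose that no $m_n$ vanishes. Then there are a step $N$ of this filtration and a $Z$-linear map $\phi\colon N\to(\La_{u''}/\mathfrak p)[x]$ such that $m_n\in N$ and $\phi(m_n)\neq0$ for infinitely many $n$. For these $n$, we have $\deg_x\phi(f_nm_n)\ge\deg f_n$. A good filtration restricts to a good filtration on $N$, so \eqref{eq:drop} gives $\deg_x\phi(f_nm_n)\le\deg f_n-n+c'$ for a constant $c'$. This is a contradiction.
\end{proof}

We now allow several marked strands. Consider the elements of $C$, $M$ and $C'$ that intertwine the actions of $Z$ for two markings, through a permutation and translation of the marked variables. They form a graded triangular matrix ring in which $\Sigma$ is an Ore set. Localization is injective by Proposition \ref{pr:induced}. After localizing, the bare transpositions $s_a$ of marked strands and the elements
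\[y_a=t_a\prod_jD_j(x_a)^{n_{i_aj}-\delta_{i_aj}}\]
are invertible, for $C$ and for $C'$. Put $\tau_a(m)=y_amy_a'^{-1}$ for $m\in\Sigma^{-1}M^\bi$. These operators commute, and $\tau_a$ shifts $x_a$ by $-1$. They are compatible with the inclusions $M^{\bi i}\subset M^\bi$, since marking one more strand multiplies $y_a$ and $y'_a$ by the same function.

\begin{Lemma}\label{le:const}
Let $N^\bi$ be the space of invariants of all $\tau_a$ in $\Sigma^{-1}M^\bi$. Then $M^\bi=N^\bi[\bx]$. Conjugation by $s_a$ identifies $N^\bi$ with $N^{s_a\bi}$, and is the identity if $i_a=i_{a+1}$. In all cases $\psi b=(s_abs_a)\psi$ for $b\in N^\bi$, where $\psi$ crosses the strands $a$ and $a+1$.
\end{Lemma}
\begin{proof}
The space $M^\bi$ is a centralizer inside $M^{i_1}$, so $\tau_1=\tau$ preserves it and is locally unipotent on it. The bijection \eqref{eq:rot} is conjugation by the product of a cyclic permutation and the last $y_a$. It therefore permutes the $\tau_a$ cyclically. So every $\tau_a$ preserves $M^\bi$ and is locally unipotent.

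The operators $-\log\tau_a$ and $x_a$ generate a Weyl algebra, and the former are locally nilpotent. Hence $M^\bi=K[\bx]$, where $K$ is its space of invariants. Expansion in $x_1^{-1},x_2^{-1},\dots$ shows that $\Sigma^{-1}K[\bx]$ has no further invariants, so $K=N^\bi$. Conjugation by $s_a$ permutes the $\tau_b$, so it identifies $N^\bi$ with $N^{s_a\bi}$.

If $i_a\ne i_{a+1}$, then $\psi$ is $s_a$ times a polynomial in $\bx$, and the last claim is clear. Otherwise put $b^s=s_abs_a$ and $c=\psi b-b^s\psi$. Then $(x_a-x_{a+1})c=b-b^s$. The twisted Leibniz rule for $\psi$ now shows that $c$ commutes with $Z$, so $c\in N^\bi[\bx]$. Since $b-b^s$ is constant in $\bx$, we get $b=b^s$ and $c=0$.
\end{proof}

\subsection{The equivalence}

\begin{Theorem}\label{th:cyl}
The functor $\Psi$ is an equivalence from local bimodules to integrable Harish-Chandra $(C,C')$-bimodules.
\end{Theorem}
\begin{proof}
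Given $M$, Lemma \ref{le:const} identifies canonically the spaces $N^\bi$ for all $\bi$ of content $k$. Call the result $N_{\mu+k}$. Let $b\mapsto i|b$ be the inclusion $N^{\bi i}\subset N^\bi$, and put $b|i=\kappa(i|b)$. The equation that characterizes $\kappa$ is preserved by the $\tau_a$ and $s_a$ belonging to $\bi$. So $b|i$ lies in $N^\bi$ and does not depend on $\bi$.

The crossing relation is in Lemma \ref{le:const}. Taking invariants in \eqref{eq:steps} and its mirror image gives \eqref{eq:mult} and \eqref{eq:right}. So $N$ is local. By Proposition \ref{pr:induced}, $M=N_\mu\otimes_{A'}C'$. The invariance of $i|b$ under $\tau$ says that $\om(b|i)=(i|b)\om$. Hence $M\cong\Psi(N)$.

Conversely, let $M=\Psi(N)$ for a local $N$. The map $N_\nu[\bx]\to M^\bi$ given by $b\mapsto\bi|b$ becomes bijective after $-\otimes_{A'^\sigma}e_\sigma C'$, by \eqref{eq:mult} and Proposition \ref{pr:induced}. So it is bijective. The elements $\bi|b$ are fixed by $\tau_1$, by the definition of $\Psi$. They are permuted by the $s_a$, so they are fixed by every $\tau_a$. Thus we recover $N$. Both constructions are natural.
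\end{proof}

\section{Bimodules over truncated shifted Yangians}

\subsection{Passing to the Coulomb branch algebra}\label{sec:Y}
A word is admissible exactly when its weight $0$ is equivalent to a weight of $\bs_\vp$.

\begin{Lemma}\label{le:Morita}
The idempotents $e$ and $e_0$ generate the same two-sided ideal of $\sC$.
\end{Lemma}
\begin{proof}
Take a weight of $\bs_\vp$ or of an admissible word, and order its integral letters by longitude. In both cases the result is admissible. Non-integral letters can be put in any order in any arrangement. So each weight of either kind is equivalent to one of the other kind.

By Lemma \ref{le:equiv}, the polynomials $f$ for which $f1_{\bs_\vp}\in\sC e\sC$ have no common zero. They form an ideal, which therefore contains $1$. The same argument puts each admissible word in $\sC1_{\bs_\vp}\sC=\sC e_0\sC$.
\end{proof}

Put $P=1_C\sC e_0$ and $Q=e_0\sC1_C$. By the lemma they are projective over $C$, and $Q\otimes_CP=Y$.

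In these terms, the equivalence $\cO^\vp_\mu\cong T^\vp_\mu\mmod$ of \cite{KTWWY,KWWY} sends $X$ to $e(P\otimes_YX)_0$. Here the subscript denotes the subspace on which all dots are nilpotent. The weights of $\bs_\vp$ equivalent to the weight $0$ of a given word are finite in number exactly when the word begins and ends with a red letter. So the simple modules killed by all $E_i$ are the finite-dimensional ones.

\begin{Theorem}\label{th:main}
There is an equivalence $\HC(Y,Y')\cong\Fun_{\ge\mu}(\cO^{\vp'},\cO^\vp)$ that respects tensor products. If $M$ corresponds to $B$, then $M\otimes_{Y'}-$ agrees on $\cO^{\vp'}_\mu$ with $B_\mu\otimes-$.
\end{Theorem}
\begin{proof}
Theorems \ref{th:ext} and \ref{th:cyl} identify $\HC(C,C')$ with the category of equivariant $(T,T')$-bimodules. We show that the two categories in the statement are the same quotient of it.

By Lemma \ref{le:closed}, $M\mapsto Q\otimes M\otimes P'$ is an exact functor to $\HC(Y,Y')$. It has the fully faithful left adjoint $P\otimes-\otimes Q'$. The bimodules $Te$ and $eT$ are equivariant, because the summands of $Te$ are stable under $E_i$ and $F_i$. So $B\mapsto eBe'$ is an exact functor to $\Fun_{\ge\mu}(\cO^{\vp'},\cO^\vp)$, with the fully faithful left adjoint $Te\otimes-\otimes e'T'$. Each is therefore a Serre quotient functor, and we must compare their kernels.

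Let $M=\Psi(N)$ and $B=T\otimes_AN$. By Lemma \ref{le:Morita}, $M$ is in the first kernel if and only if $eMe'=0$. By (C2), $C'e'$ is generated over $A'$ by diagrams with admissible top. So this is equivalent to $eN_\mu e'=0$. Since $b\mapsto\bi|b$ is injective and preserves admissibility, it is also equivalent to $eN_\nu e'=0$ for all $\nu$. This implies $eBe'=0$. Conversely, if $eBe'=0$, then
\[eN_\nu e'=\sum_ieA\,(N_{\nu+\alpha_i}|i)\,A'e'=\sum_ieA\,(eN_{\nu+\alpha_i}e'|i)\,A'e',\]
which vanishes by descending induction. So the kernels agree.

The two left adjoints correspond to each other and respect tensor products, so the equivalence does too. Finally, for a $C'$-module $X$ on which $\La$ is locally finite, we have $(\Psi(N)\otimes_{C'}X)_0=N_\mu\otimes_{A'}X_0$. If $X_0$ is a $T'$-module this equals $B_\mu\otimes X_0$, which gives the last statement.
\end{proof}

Combining this with Proposition \ref{pr:simples} gives Theorem \ref{th:B}.

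\begin{Corollary}\label{co:simples}
The category $\HC(Y,Y')$ has finite length. Its simple objects are indexed by $\bigsqcup_{\nu\ge\mu}\Fin^\vp_\nu\times\Fin^{\vp'}_\nu$, and its complexified Grothendieck group is $\bigoplus_{\nu\ge\mu}\Hom_\fg(V^{\vp'}[\nu],V^\vp[\nu])$.
\end{Corollary}

\begin{Remark}
Taking $M=Y$, we see that the lattice of two-sided ideals of $Y$ is the lattice of subobjects of the identity functor in $\Fun_{\ge\mu}(\cO^\vp,\cO^\vp)$.
\end{Remark}

\subsection{Affine Grassmannian slices}
Assume now that $\Gamma$ is of type ADE and that $\mu$ is dominant. Then our grading is positive, and $\oW^\la_\mu$ is a conical symplectic singularity. Its symplectic leaves are indexed by the dominant weights between $\mu$ and $\la$ \cite{KWWY14}.

We use the main theorem of Losev \cite{Lo} in the following case. Let $X$ be a conical symplectic singularity whose slices in codimension $2$ have the form $\CC^2/(\Z/n)$, and fix a filtered quantization. Its simple Harish-Chandra bimodules of full support correspond to the irreducible representations of a quotient of the algebraic fundamental group of $X^{\mathrm{reg}}$. If the quantization of each slice has parameter $0$, so that it is the generalized Weyl algebra of $x^n$, this is the quotient by the normal closure of the local groups $\Z/n$.

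For dominant $\nu\ge\mu$, let $Y^{(\nu)}$ be the algebra $Y^\vp_\mu$ with $m=1$, $\la_1=\nu$ and $\vp_1=0$.

\begin{Lemma}\label{le:rigid}
A nonzero Harish-Chandra $(Y^{(\nu)},Y^{(\nu')})$-bimodule exists only if $\nu=\nu'$. It then has finite length, and all its composition factors are $Y^{(\nu)}$.
\end{Lemma}
\begin{proof}
Since $V(\nu)$ is irreducible, Proposition \ref{pr:simples} shows that any nonzero subobject of $T^{(\nu)}$ contains the generating component of weight $\nu$. By Theorem \ref{th:main}, the algebra $Y^{(\nu)}$ is simple. So it embeds, as a left module, in a finite sum of copies of any nonzero Harish-Chandra bimodule $M$. Hence $\gr M$ has full support on $X=\oW^\nu_\mu$, and likewise on $\oW^{\nu'}_\mu$. Comparing its annihilators in $\La$ gives $\nu=\nu'$. The generic rank of $\gr M$ bounds the length of $M$.

It remains to see that Losev's group is trivial. The map $X\to\Spec\La_v$ is flat. Over the complement $U$ of the divisors $x_a=x_b$ and $x_a=0$, it is a torus bundle with coordinates $t_a$. The localization results of \cite[\S\S5--6]{BFN} give its \'etale local form at a general point of each divisor.
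\begin{itemize}
\item Along $x_a=x_b$ it is smooth. If $n_{i_ai_b}=1$, it has coordinates $\xi=(x_a-x_b)t_a$ and $\eta=t_a^{-1}$ with $\xi\eta=x_a-x_b$, and $t_at_b$ is invertible.
\item Along $x_a=0$, with $i_a=i$, it is the product of a smooth variety and the surface $\xi\eta=x_a^{\nu^i}$, where $\xi=t_a$ and $\eta=t_a^{-1}x_a^{\nu^i}$.
\end{itemize}
The second case accounts for all leaves of codimension $2$. The same formulas describe the $\hbar$-adic completion of $Y^{(\nu)}_\hbar$ there, so each slice has parameter $0$.

The group $\pi_1(X^{\mathrm{reg}})$ is generated by the loops $\ell_a$ that rotate $t_a$, and by the image of $\pi_1(U)$ under the section $t=1$. The polynomial representation extends this section over the affine space $\Spec\La_v$. By the local forms, it lies in $X^{\mathrm{reg}}$ outside codimension $2$. So $\pi_1(U)$ maps trivially.

The first local form gives $\ell_a=\ell_b$ when the labels are adjacent. The second puts $\ell_a$ in a local group $\Z/\nu^{i_a}$ when $\nu^{i_a}>0$. Every connected component of the support of $v$ contains a vertex with $\nu^i>0$, because $\mu$ is dominant and the Cartan matrix is positive definite. So the quotient is trivial.
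\end{proof}

\begin{Theorem}\label{th:conical}
If $\Gamma$ is of type ADE and $\mu$ is dominant, then every Harish-Chandra $(Y,Y')$-bimodule has finite length and integrable composition factors.
\end{Theorem}
\begin{proof}
By Proposition \ref{pr:simples} and Theorem \ref{th:main}, the regular bimodule $Y$ has a finite filtration by quotients of products $M_1\otimes_{Y^{(\nu)}}M_2$ of integrable Harish-Chandra bimodules. The same holds for $Y'$. So any Harish-Chandra bimodule $M=Y\otimes M\otimes Y'$ has a finite filtration by quotients of bimodules
\[M_1\otimes_{Y^{(\nu)}}\big(M_2\otimes_YM\otimes_{Y'}M_3\big)\otimes_{Y^{(\nu')}}M_4,\]
with every $M_j$ integrable and Harish-Chandra. Lemma \ref{le:rigid} applies to the middle factor. Hence $M$ has a finite filtration by quotients of the bimodules $M_1\otimes_{Y^{(\nu)}}M_4$. These are integrable by Lemma \ref{le:closed}, and have finite length by Corollary \ref{co:simples}.
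\end{proof}

\end{document}
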